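\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Cyl}{\mathcal C}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}

\title{Non-Gibbsian stationary measures for translation invariant reversible lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In every dimension $d\geq3$ we construct a lattice gas with finitely many species which satisfies detailed balance and has a stationary measure that is neither reversible nor canonical Gibbs. The interaction and the rates are translation invariant and of finite range, and every nearest neighbour jump to a free site has positive rate. Thus the Holley--Stroock theorem, in its version for conservative dynamics, holds exactly in dimensions one and two.
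\end{abstract}

\tableofcontents

\section{Introduction}

A Markov dynamics on $\Z^d$ which is in detailed balance with a Hamiltonian leaves all its Gibbs measures invariant. A basic question is whether there are other stationary measures. Holley \cite{holley} showed by a free energy argument that a translation invariant stationary measure of a stochastic Ising model is Gibbs. The corresponding theory for conservative dynamics, with canonical Gibbs measures, is developed by Georgii in \cite{georgii}.

Holley and Stroock \cite{hs} removed the translation invariance of the measure in dimensions $d\leq2$. They bound the free energy dissipated in a box by the flux through its boundary. For $d\geq3$ this bound leaves room for a steady state which is supplied with free energy from infinity. It is a long-standing problem whether a homogeneous short range dynamics can have such a state, see \cite[Chapter IV]{liggett} and \cite{jk}.

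In this paper we solve this problem for lattice gases with several species. Such states exist in every dimension $d\geq3$.

A configuration of $q$ species is a map $\eta\colon\Z^d\to\{0,1\}^q$. For $x\neq y$ and a nonempty set $I\subset\{1,\dots,q\}$ let $T^I_{xy}$ exchange $\eta^i(x)$ and $\eta^i(y)$ for all $i\in I$. A \emph{lattice gas} is the Feller process with generator
\begin{equation}\label{gen}
Lf(\eta)=\sum_{x,y,I}c^I(x,y,\eta)\big(f(T^I_{xy}\eta)-f(\eta)\big),
\end{equation}
where the sum runs over ordered pairs and the rates $c^I\geq0$ satisfy the following.
\begin{description}
\item[A1] The rates are translation invariant. They vanish if $|x-y|$ is large, and depend only on the sites within a fixed distance of $x$.
\item[A2] There is a translation invariant finite range Hamiltonian $H$ such that $c\circ T=c\,e^{H\circ T-H}$ for $c=c^I(x,y,\cdot)$ and $T=T^I_{xy}$.
\item[A3] $c^{\{i\}}(x,y,\eta)>0$ whenever $|x-y|=1$ and $\eta^i(x)\neq\eta^i(y)$.
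\end{description}
Assumption \textbf{A3} excludes kinetic constraints and hidden conservation laws. A measure is \emph{canonical Gibbs} if, given the configuration outside a box and the $q$ particle numbers inside, the configuration in the box has weights proportional to $e^{-H}$.

\subsubsection*{Stationary measures in dimension three and higher}

Our main result is the following, cf.\ Theorem \ref{main}.

\begin{thma}
Let $d\geq3$. There is a lattice gas on $\Z^d$ with $d+2$ species which satisfies \textbf{A1}--\textbf{A3} and has a stationary measure $\nu$ that is neither canonical Gibbs nor reversible. More precisely, $H$ does not depend on $\eta^1$ and $\eta^2$, and yet the density $x\mapsto\nu(\eta^1(x))$ is not constant.
\end{thma}

The restriction on the dimension is sharp. The next statement is the argument of \cite{hs} in our setting, and we claim no novelty for it.

\begin{thmb}
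Let $d\leq2$. Every stationary measure of a lattice gas satisfying \textbf{A1}--\textbf{A3} is reversible and canonical Gibbs.
\end{thmb}

Our example needs two conserved species which can also jump together. It does not decide the question for translation invariant spin flip dynamics, or for a single species.

\subsubsection*{The construction}

The densities $\rho=(\rho^1,\rho^2)$ of the first two species approximately solve a parabolic system. Since De Giorgi's example \cite{degiorgi} it has been known that symmetric elliptic systems in $d\geq3$ need not have the regularity and Liouville properties of scalar equations. We use a system with a nonconstant stationary solution $\rho_*(u)$ which depends only on the direction $u/|u|$. Three difficulties have to be overcome.

First, the rates are fixed, so the approximation has a fixed error on each of infinitely many scales. We therefore let the mobility depend on the density in such a way that deviations from $\rho_*$ are carried outwards. This respects detailed balance and makes the distance to $\rho_*$ contract from one scale to the next smaller one (Proposition \ref{decay}).

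Second, the particle system must inherit the contraction with failure probabilities which are summable over the scales. We obtain this from a local entropy dissipation inequality which survives conditioning on rare events (Proposition \ref{step}).

Third, translation invariant rates cannot depend on $x/|x|$. We store this direction in a Gibbs state of the other $d$ species, which form stacks of independent Ising hyperplanes. They affect the rates of the first two species but not their energy. Hence they remain in equilibrium and act as a time-dependent environment.

\subsubsection*{Related work}

The method of Holley and Stroock has been extended to lattice diffusions by Fritz \cite{fritz}, see also Bogachev, R\"ockner and Wang \cite{brw}, and to the long-time behaviour of reversible particle systems in $d\leq2$ by Jahnel and K\"oppl \cite{jk}. For the symmetric exclusion process, the theorem of Liggett and Spitzer describes the extremal stationary measures in any dimension by bounded harmonic functions \cite[Chapter VIII]{liggett}. For simple random walk these are constant. Theorem A shows that no such Liouville property holds for general reversible lattice gases. We know of no earlier counterexample under \textbf{A1}--\textbf{A3}.

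The profile $\rho_*$ is modelled on the examples of De Giorgi \cite{degiorgi} and of Giusti and Miranda \cite{gm}. A nonsymmetric example with two components is due to Frehse \cite{frehse}. Iterating a decay estimate inherited from a scaling limit is the compactness method of Avellaneda and Lin \cite{al}. Section \ref{secenv} uses the two-block argument of Guo, Papanicolaou and Varadhan \cite{gpv}, the idea of making it stable under rare events \cite{kov}, and the integration by parts for non-gradient currents from the work of Varadhan and Quastel \cite{quastel}. We prove the versions that we need.

\subsubsection*{Organization of the article}

Section \ref{seclow} recalls the entropy method and proves Theorem B. Section \ref{secpde} treats the parabolic system. Section \ref{secenv} transfers its stability to two species of particles in a given environment. Section \ref{sechost} constructs the environment and proves Theorem A.

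\section{Reversible lattice gases}\label{seclow}

We call a triple $(x,y,I)$ a \emph{move based at $x$}, and write $c$ and $T$ for its rate and its exchange map. We write $\Lambda(r)=\{x\in\Z^d:|x|_\infty\leq r\}$. For functions of a configuration in a finite box, $\|\cdot\|$ is the $\ell^2$ norm with respect to counting measure. The Hellinger distance $\|\sqrt F-\sqrt{F'}\|$ does not increase when $F$ and $F'$ are replaced by marginals.

A measure $\nu$ is reversible if and only if the measure $\nu(d\eta)c(\eta,d\eta')$ is symmetric, where $c(\eta,d\eta')$ is the jump kernel. By \textbf{A2}, this says that $\nu$ transforms with the Gibbs factor under every transition of positive rate. By \textbf{A3}, such transitions connect any two configurations in a box with the same particle numbers. So the reversible measures are exactly the canonical Gibbs measures, cf.\ \cite{georgii}.

We will use twice the following observation. Let $F$ be the law of a random configuration $\eta$ restricted to a box. Any move changes the restriction in one of at most $4^q$ ways, so
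\begin{equation}\label{ratio}
\limsup_{\epsilon\to0}\ \E\,\frac{F(T\eta)+\epsilon}{F(\eta)+\epsilon}\leq4^q,
\end{equation}
uniformly in the law of $\eta$.

\begin{proof}[Proof of Theorem B]
Let $\nu$ be stationary. Choose $r$ such that a move based at $x$, its rate and its energy difference involve only $x+\Lambda(r)$. Let $F_j$ be the marginal of $\nu$ on $\Lambda(2jr)$, and $H_j$ the sum of the interactions inside this box. Call a move interior if it is based in $\Lambda((2j-1)r)$, and put
\[
s_j=\big\|\sqrt{(cF_j)\circ T}-\sqrt{cF_j}\big\|^2,\qquad D_j=\sum_{\text{interior moves}}s_j .
\]
For each move, $s_j$ is bounded and nondecreasing in $j$.

Let $U$ be the increment of $\log(F_j+\epsilon)+H_j$ under a move. Stationarity gives $\sum\nu(cU)=0$. For an interior move, $U\leq2(e^{U/2}-1)$ and \textbf{A2} give $\limsup_{\epsilon\to0}\nu(cU)\leq-s_j$. There are at most $Cj^{d-1}\leq Cj$ other moves with $U\not\equiv0$, and they are interior for $j+1$. Since $U\circ T=-U$, they satisfy
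\[
\nu(cU)=\sum_{U>0}\big(cF_{j+1}-(cF_{j+1})\circ T\big)U\leq2\sqrt{s_{j+1}}\,\nu(cU_+^2)^{1/2}\leq C\sqrt{s_{j+1}}
\]
for small $\epsilon$, by \eqref{ratio}. Hence $D_j\leq Cj$ and $D_j^2\leq Cj(D_{j+1}-D_j)$. If $D_j>0$, this yields $D_{j+1}^{-1}\leq D_j^{-1}-(2Cj)^{-1}$, which cannot hold for all large $j$. So all $s_j$ vanish and $\nu$ is reversible.
\end{proof}

\section{A parabolic system with a stable singular solution}\label{secpde}

From now on $d\geq3$. We write $\hat u=u/|u|$ for $u\in\R^d$, and $B_r$ for the Euclidean ball centred at the origin. We identify $\R^2$ with the first two coordinates of $\R^d$, and denote by $\omega'\in\R^2$ the projection of $\omega\in S^{d-1}$.

\subsection{The coefficients}

Let $I$ range over $\{1\},\{2\},\{1,2\}$, and let $\xi_I\in\{0,1\}^2$ be the indicator vector of $I$. For $\omega\in S^{d-1}$ put
\[
t_I=\xi_I-(\xi_I\cdot\omega)\omega\in\R^d,\qquad S=\sum_I|t_I|^2\,\xi_I\otimes\xi_I\in\R^{2\times2}.
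\]
At most one $t_I$ vanishes, and any two of the $\xi_I$ span $\R^2$. So $S$ is positive definite. For $b\in\R^2$ define $d\times d$ matrices by
\[
A_I(\omega,b)=W_IW_I^{\top},\qquad W_I=\Id+(\xi_I\cdot S^{-1}b)\,\omega\otimes t_I .
\]
Since $t_I\perp\omega$, we have $\det W_I=1$ and $A_It_I=t_I+(\xi_I\cdot S^{-1}b)|t_I|^2\omega$. Thus $A_I$ is positive definite, continuous in $(\omega,b)$, and
\begin{equation}\label{steer}
\sum_I\xi_I\otimes A_It_I=\sum_I\xi_I\otimes t_I+b\otimes\omega .
\end{equation}

Let $a\in(0,\frac14]$ and $\tau\in(0,\frac18]$ be parameters. Put $M=\sum_I\xi_I\otimes\xi_I$ and, for $w,p\in\R^2$,
\[
K(w)=\sqrt{\tau^2+|w|^2}-\tau,\qquad b(\omega,p)=\frac{d-1}{d-2}M\omega'-DK(p-a\omega').
\]
We abbreviate $A_I[\omega,p]=A_I(\omega,b(\omega,p))$. Since $|DK|\leq1$, the eigenvalues of these matrices lie in $[C_0^{-1},C_0]$, where $C_0$ depends only on $d$.

Fix a smooth function $\lambda\colon[0,1]\to\R$ with $\lambda'>0$ and $\lambda(s)=\log\frac s{1-s}$ on $[\frac14,\frac34]$. We apply it to vectors componentwise. Let $\psi_{\{1\}}=\psi_{\{2\}}=1$. Fix a continuous $\psi_{\{1,2\}}\colon\R^2\to[0,1]$ which equals $1$ for $|p|\leq\frac12$ and $0$ for $|p|\geq1$. Our system is
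\begin{equation}\label{pde}
\partial_t\rho=\dv J,\qquad J=\sum_I\psi_I(p)\,\xi_I\otimes A_I[\hat u,p]\nabla(\xi_I\cdot p),\qquad p=\lambda(\rho).
\end{equation}

\begin{Def}
Let $\Cyl_r=(-r^2,0)\times B_r$. A weak solution is a map $\rho\colon\Cyl_1\to[0,1]^2$ with $\nabla\rho\in L^2(\Cyl_1)$ such that
\begin{equation}\label{weak}
\int(\rho_t-\rho_s)\cdot\varphi\,du=-\int_s^t\!\!\int J:\nabla\varphi
\end{equation}
for all $s<t$ and all $\varphi\in C_c^\infty(B_1;\R^2)$.
\end{Def}

Put $p_*(u)=a\hat u'$ and $\rho_*=\lambda^{-1}(p_*)$. Then $\nabla(\xi_I\cdot p_*)=at_I/|u|$, which is locally square integrable because $d\geq3$. By \eqref{steer} the flux of $\rho_*$ is
\[
J_*=aM\Big(\nabla\hat u'+\frac{d-1}{d-2}\,\hat u'\otimes\frac u{|u|^2}\Big).
\]
Away from the origin, $\Delta\hat u'=-(d-1)\hat u'/|u|^2$ and $\dv(\hat u'\otimes u/|u|^2)=(d-2)\hat u'/|u|^2$. Since $|J_*|\leq C/|u|$, we get $\dv J_*=0$ in distributions on $\R^d$. So $\rho_*$ is a stationary weak solution.

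\subsection{Decay of the excess}

We define the \emph{excess} of $\rho$ by
\[
\mathcal E(r)=r^{-d-2}\iint_{\Cyl_r}|\rho-\rho_*|^2 .
\]

\begin{Prop}\label{decay}
There are $a,\tau,\delta_0>0$, depending only on $d$, such that every weak solution with $\mathcal E(1)\leq\delta_0$ satisfies $\mathcal E(\frac12)\leq\frac12\mathcal E(1)$.
\end{Prop}

\begin{proof}
Let $w=p-p_*$, so that $|w|$ is comparable to $|\rho-\rho_*|$. Write $J=\mathbf A\nabla p$. The tensor $\mathbf A$ is bounded, and the terms with $|I|=1$ give $\mathbf AG:G\geq C_0^{-1}|G|^2$. By \eqref{steer},
\begin{equation}\label{split}
J=\mathbf A\nabla w+J_*-a\,DK(w)\otimes\frac u{|u|^2}+J',
\end{equation}
where $|J'|\leq Ca/|u|$, and $J'=0$ unless $|p|>\frac12$. In the latter case $|w|\geq\frac14$ and $K(w)\geq\frac18$. Therefore
\begin{equation}\label{mismatch}
|J'|^2\leq Ca^2K(w)/|u|^2,
\end{equation}
with $C$ independent of $a$ and $\tau$.

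Let $\zeta(t,u)\geq0$ be a smooth cutoff which equals $1$ on $\Cyl_{1/2}$, vanishes near $t=-1$ and near $|u|=1$, and is radial and nonincreasing in $u$. The function
\[
\Phi=\sum_{i=1}^2\int_{\rho_*^i}^{\rho^i}(\lambda(s)-p_*^i)\,ds
\]
is comparable to $|w|^2$. As $\rho\in L^2H^1$ and $\partial_t\rho\in L^2H^{-1}$, mollification in time shows that
\[
\frac d{dt}\int\Phi\zeta^2=\int\Phi\,\partial_t\zeta^2-\int J:\nabla(w\zeta^2).
\]
We insert \eqref{split}. The term $J_*$ does not contribute. Since $\dv(u/|u|^2)=(d-2)/|u|^2$, the third term contributes
\[
-a(d-2)\int\frac{K(w)\zeta^2}{|u|^2}+a\int\big(w\cdot DK(w)-K(w)\big)\frac{u\cdot\nabla\zeta^2}{|u|^2}.
\]
The last integral is nonpositive, because $K$ is convex with $K(0)=0$ and $u\cdot\nabla\zeta^2\leq0$. We estimate the terms $\mathbf A\nabla w$ and $J'$ by Young's inequality and \eqref{mismatch}, and find
\[
\frac d{dt}\int\Phi\zeta^2+\frac1{2C_0}\int|\nabla w|^2\zeta^2+\big(a(d-2)-Ca^2\big)\int\frac{K(w)\zeta^2}{|u|^2}\leq C\int_{B_1}|w|^2 .
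\]
Fix $a$ with $Ca\leq\frac12$. Integration in time gives
\begin{equation}\label{cacc}
X:=\sup_{-1/4<t<0}\int_{B_{1/2}}|w|^2+\iint_{\Cyl_{1/2}}\big(|\nabla w|^2+K(w)\big)\leq C\mathcal E(1),
\end{equation}
where $C$ does not depend on $\tau$.

The H\"older and Sobolev inequalities give $\iint_{\Cyl_{1/2}}|w|^{2+4/d}\leq CX^{1+2/d}$. Distinguishing $|w|\leq\tau$ from $|w|>\tau$, we also have
\[
|w|^2\leq3\tau K(w)+\tau^{-4/d}|w|^{2+4/d}.
\]
With \eqref{cacc} we obtain $\mathcal E(\frac12)\leq C\tau\mathcal E(1)+C\tau^{-4/d}\mathcal E(1)^{1+2/d}$. It remains to choose first $\tau$ and then $\delta_0$ small.
\end{proof}

The parameters $a,\tau,\delta_0$ are fixed from here on.

\section{Two species in a time-dependent environment}\label{secenv}

In this section $q=2$. We realize \eqref{pde} by jumps of a large finite range $\ell$.

\subsection{The rates}

For $s\in[0,1]^2$ let $o_I(s)=\prod_{i\in I}s^i$ and $e_I(s)=\prod_{i\in I}(1-s^i)$. Put
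\[
m_{\{i\}}(s)=\lambda'(s^i),\qquad m_{\{1,2\}}(s)=\frac{\psi_{\{1,2\}}(\lambda(s))}{o_{\{1,2\}}(s)\,e_{\{1,2\}}(s)} .
\]
The last function is understood to vanish outside $(\frac14,\frac34)^2$, and it is continuous. For $p=\lambda(\rho)$ the chain rule gives
\begin{equation}\label{mob}
m_I(\rho)\big(e_I(\rho)\nabla o_I(\rho)-o_I(\rho)\nabla e_I(\rho)\big)=\psi_I(p)\nabla(\xi_I\cdot p).
\end{equation}

Let $Z=[-1,1]^d$. For symmetric $A$ with eigenvalues in $[C_0^{-1},C_0]$ we choose a continuous, strictly positive kernel $k(A,z)$, even in $z\in Z$, with $\int_Zk(A,z)\,z\otimes z\,dz=A$. For instance, take a small $c_0>0$, put $A'=A-c_0\int_Zz\otimes z\,dz$, and let
\[
k(A,z)=c_0+(\det A')^{-1/2}k_0(A'^{-1/2}z).
\]
Here $k_0\geq0$ is continuous, radial, supported in $\{|z|\leq C_0^{-1/2}\}$, and $\int k_0\,z\otimes z\,dz=\Id$. We set
\[
\kappa_I(z,\omega,s)=m_I(s)\,k\big(A_I[\omega,\lambda(s)],z\big).
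\]
These functions are continuous and bounded. For $|I|=1$ they are bounded away from zero.

Let $Z_\ell=\Lambda(\ell)\setminus\{0\}$, let $\bar\eta(x)$ be the average of $\eta$ over $x+\Lambda(\ell)$, and let
\[
j^I_{xy}=o_I(\eta(x))\,e_I(\eta(y))-e_I(\eta(x))\,o_I(\eta(y))\in\{0,\pm1\}.
\]
An \emph{environment} is a family $\omega_s(x)\in S^{d-1}$, $s\geq0$, $x\in\Z^d$, which is piecewise constant in $s$. At time $s$ the rates are
\begin{equation}\label{rates}
c^I(x,x+z,\eta)=\ell^{-d}\,\kappa_I\big(z/\ell,\omega_s(x),\bar\eta(x)\big)\,|j^I_{x,x+z}|,\qquad z\in Z_\ell .
\end{equation}
Such a move transfers the vector $j^I_{xy}\xi_I$ from $x$ to $y=x+z$. It preserves $\bar\eta(x)$ and changes the sign of $j^I_{xy}$. In particular $c\circ T=c$.

We fix a deterministic environment and keep only the moves based in a finite set $\Gamma$. This gives a finite, time-inhomogeneous Markov chain. Its law $\PP$ also records which move causes each jump. Initially the variables $\eta^i(x)$ are independent with means $\rho_*^i(x)$, where $\rho_*(0)=(\frac12,\frac12)$.

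Fix a final time $s_1>0$. For $N\in\mathbb N$ put $R=N\ell$ and
\begin{align*}
\mathsf E_N&=\frac1{N^2R^d}\int_{(s_1-N^2)_+}^{s_1}\int_{B_R}|\bar\eta_s(\lfloor y\rfloor)-\rho_*(y)|^2\,dy\,ds,\\
\mathsf W_N&=\frac1{N^2R^d}\int_{(s_1-N^2)_+}^{s_1}\int_{B_R}|\omega_s(\lfloor y\rfloor)-\hat y|\,dy\,ds .
\end{align*}

\begin{Prop}\label{step}
For every $\delta\in(0,\delta_0]$ there are $\ell,N_0\in\mathbb N$ and $\varepsilon>0$ with the following property. Let $N\geq N_0$ be even, $s_1>0$, $\Gamma\supset\Lambda(5R)$ and $\mathsf W_N\leq\varepsilon$. Then
\[
\PP\big(\mathsf E_N\leq\delta,\ \mathsf E_{N/2}>\delta\big)\leq N^{-1/2}.
\]
\end{Prop}

The proof takes up the rest of this section. If the statement fails, there is a sequence of systems with $\ell\to\infty$, $N\to\infty$ and $\mathsf W_N\to0$ for which the event
\[
\mathcal A=\{\mathsf E_N\leq\delta,\ \mathsf E_{N/2}>\delta\}
\]
has probability larger than $N^{-1/2}$. All limits refer to this sequence. There is no relation between the growth of $\ell$ and that of $N$.

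We pass to the time variable $t$ given by $s=s_1+N^2t$, and write $\eta_t$, $\omega_t$ accordingly. Here $t\in[t_0,0]$ with $t_0=\max\{-1,-s_1/N^2\}$. We may assume $t_0\to t_*$.

\subsection{Entropy dissipation}

\begin{Def}
A law $\Q$ is admissible if $\Q=\PP(\,\cdot\,|\mathcal B)$ for an event $\mathcal B$ with $\PP(\mathcal B)\geq N^{-2}$.
\end{Def}

We use Girsanov's theorem for point processes \cite{jacod,leonard} in the following form. If $\Q\ll\PP$, then under $\Q$ the moves have predictable intensities $N^2\tilde c$, and
\begin{equation}\label{girsanov}
N^2\,\E_\Q\int_{t_0}^0\sum_{\text{moves}}\Big(\tilde c\log\frac{\tilde c}c-\tilde c+c\Big)dt\leq\E_\Q\log\frac{d\Q}{d\PP}.
\end{equation}
For admissible $\Q$ the right-hand side is at most $2\log N$.

Let $F^n_t$ be the law under $\Q$ of $\eta_t$ restricted to $\Lambda_n=\Lambda(3R+2n\ell)$, for $0\leq n\leq N$. For $x,y\in\Lambda_n$ put
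\[
h^n_t(x,y)=\sum_{i=1}^2\Big\|\sqrt{F^n_t\circ T^{\{i\}}_{xy}}-\sqrt{F^n_t}\Big\|,\qquad h_t=h_t^0 .
\]
This quantity is nondecreasing in $n$. By the triangle inequality it also bounds the corresponding norm for $T^{\{1,2\}}_{xy}$.

\begin{lma}\label{diss}
For large $\ell$ and $N$, every admissible $\Q$ and every $v\in\Lambda(R/4)$ satisfy
\[
\int_{t_0}^0R^{-d}\sum_{x\in\Lambda(3R/2)}h_t(x,x+v)^2\,dt\leq C\,\frac{(|v|+\ell)^2}{R^2},
\]
where $C$ depends only on $d$.
\end{lma}

\begin{proof}
Let $\Lambda_n'=\Lambda(3R+(2n-1)\ell)$ and
\[
D_n=N^2R^{-d}\ell^{-d}\int_{t_0}^0\sum_{x\in\Lambda_n'}\sum_{z\in Z_\ell}h^n_t(x,x+z)^2\,dt .
\]
We first show that $D_0\leq C$. Fix $n<N$, write $F=F^n_t$, and let $U$ be the increment of $\log(F+\epsilon)$ under a move. The entropy $\sum(F+\epsilon)\log(F+\epsilon)$ is absolutely continuous in $t$ with derivative $N^2\sum\E_\Q[\tilde cU]$. For small $\epsilon$ its modulus is at most $CR^d$. With $\phi(U)=N(e^{U/N}-1)$, Young's inequality reads
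\[
\tilde cU\leq N\Big(\tilde c\log\frac{\tilde c}c-\tilde c+c\Big)+c\,\phi(U).
\]
Using \eqref{girsanov} and $N\log N\leq R^d$ we get
\begin{equation}\label{balance}
-CR^d\leq N^2\int_{t_0}^0\sum_{\text{moves}}\E_\Q[c\,\phi(U)]\,dt .
\end{equation}

Consider a move based in $\Lambda_n'$. Both $c$ and $T$ involve only $\Lambda_n$. Since $\phi(U)\leq2(e^{U/2}-1)$ and $c\circ T=c$,
\[
\limsup_{\epsilon\to0}\E_\Q[c\,\phi(U)]\leq2\sum c\big(\sqrt F\sqrt{F\circ T}-F\big)=-\sum c\big(\sqrt{F\circ T}-\sqrt F\big)^2,
\]
uniformly in $t$. For $|I|=1$ we have $c\geq\ell^{-d}/C$ whenever $T\eta\neq\eta$. So in the limit these moves contribute at most $-R^dD_n/C$ to \eqref{balance}.

All other moves with $U\not\equiv0$ are based in $\Lambda'_{n+1}\setminus\Lambda'_n$, which has at most $CR^d/N$ sites. For these put $G=F^{n+1}_t$. We pair each configuration with its image under $T$ and use $U\circ T=-U$. This gives
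\[
\E_\Q[c\,\phi(U)]\leq\sum_{U>0}c\Big((G-G\circ T)_+\,\phi(U)+G\big(\phi(U)+\phi(-U)\big)\Big).
\]
For $U>0$ and $N\geq4$ we have $\phi(U)\leq Ce^{U/2}$ and $\phi(U)+\phi(-U)\leq Ce^U/N$. Moreover $(G-G\circ T)_+\leq2\sqrt G\,|\sqrt G-\sqrt{G\circ T}|$. By the Cauchy--Schwarz inequality and \eqref{ratio}, for small $\epsilon$,
\[
\E_\Q[c\,\phi(U)]\leq C\ell^{-d}\big(h^{n+1}_t(x,y)+N^{-1}\big).
\]
We sum over these moves and apply the Cauchy--Schwarz inequality again. Since $h^n\leq h^{n+1}$, \eqref{balance} becomes
\[
D_n\leq C_1+C_1\sqrt{N(D_{n+1}-D_n)},\qquad0\leq n<N .
\]

Suppose that $D_0\geq2C_1$. Then $D_{n+1}-D_n\geq D_n^2/(4C_1^2N)$ for all $n<N$. So the sequence passes from $2^kD_0$ to $2^{k+1}D_0$ in at most $1+4C_1^2N2^{-k}/D_0$ steps. Trivially $D_N\leq CN^2$. It follows that $N\leq C\log N+8C_1^2N/D_0$, and hence $D_0\leq C$.

Now let $v\in\Lambda(R/4)$. The identity $T_{xw}=T_{xy}T_{yw}T_{xy}$ for distinct sites gives $h_t(x,w)\leq2h_t(x,y)+h_t(y,w)$. Let $n=2+\lfloor4|v|_\infty/\ell\rfloor$ and
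\[
x_k=x+\lfloor kv/n\rfloor+z_k,\qquad0\leq k\leq n,
\]
where $z_0=z_n=0$ and the other $z_k$ are independent and uniform in $\Lambda(\ell/4)$. Then $h_t(x,x+v)^2\leq4n\sum_kh_t(x_k,x_{k+1})^2$. The path stays in $\Lambda_0'$. Each step lies in $\Lambda(\ell)$ and takes any given value with probability at most $C\ell^{-d}$. We sum over $x$ and average over the $z_k$. This bounds the quantity in the lemma by $Cn^2D_0/N^2$.
\end{proof}

For a function $g=g(t,x,\eta)$ we write
\[
\langle g\rangle=\int_{t_0}^0R^{-d}\sum_{x\in\Lambda(3R/2)}\E_\Q\,g(t,x,\eta_t)\,dt .
\]

\begin{lma}\label{ibp}
Let $\Q$ be admissible, $v\in\Lambda(2\ell)$ and $T=T^I_{x,x+v}$. Let $g$ and $j$ depend on $\eta$ only in $\Lambda_0$, with $g\circ T=g$, $j\circ T=-j$ and $|j|\leq1$ for every $x$. Then
\[
N|\langle gj\rangle|\leq C\langle g^2\rangle^{1/2}.
\]
\end{lma}

\begin{proof}
With $F=F^0_t$ we have
\[
|\E_\Q[gj]|=\frac12\Big|\sum gj\,(F-F\circ T)\Big|\leq h_t(x,x+v)\,(\E_\Q g^2)^{1/2}.
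\]
Now apply the Cauchy--Schwarz inequality and Lemma \ref{diss}.
\end{proof}

\subsection{Compactness}

For $\varphi\in C_c^\infty(B_1;\R^2)$ let $\pi_t(\varphi)=R^{-d}\sum_x\varphi(x/R)\cdot\eta_t(x)$. We set $\pi_t=\pi_{t_0}$ for $t<t_0$. For $s<t$, Dynkin's formula expresses $\pi_t(\varphi)-\pi_s(\varphi)$ as a drift plus a $\PP$-martingale. The jumps have size $O(R^{-d}/N)$ and total rate $O(N^2R^d)$, so the martingale has variance $O(R^{-d})$. Under an admissible $\Q$ its first absolute moment is therefore $O(NR^{-d/2})=o(1)$. We obtain
\begin{equation}\label{dynkin}
\E_\Q[\pi_t(\varphi)-\pi_s(\varphi)]=\sum_I\ell^{-d}\sum_{z\in Z_\ell}N\langle g^I_z\,j^I_{x,x+z}\rangle+o(1),
\end{equation}
uniformly in $s$, $t$ and $\Q$, where
\[
g^I_z=1_{[s,t]}\,\kappa_I\big(z/\ell,\omega(x),\bar\eta(x)\big)\,N\xi_I\cdot\Big(\varphi\Big(\frac{x+z}R\Big)-\varphi\Big(\frac xR\Big)\Big).
\]
This function is bounded and invariant under $T^I_{x,x+z}$.

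\begin{lma}\label{limit}
Along a subsequence there are admissible laws $\Q$ with $\Q(\mathcal A)=1$, and a deterministic, weakly continuous curve of maps $\rho_t\colon B_1\to[0,1]^2$, such that
\[
\pi_t(\varphi)\to\int\rho_t\cdot\varphi\,du\quad\text{in $\Q$-probability}
\]
for all $t\in[-1,0]$ and all $\varphi$. If $t_*>-1$, then $\rho_t=\rho_*$ for $t\leq t_*$.
\end{lma}

\begin{proof}
Enumerate the rational times and a family of test functions which is dense in $L^1(B_1)$. Partition $\mathcal A$ according to the values of $\pi_t(\varphi)$, rounded to multiples of $1/n$, for the first $n$ times and test functions. Let $n\to\infty$ so slowly that there are at most $N^{1/2}$ cells. Some cell $\mathcal B$ has $\PP(\mathcal B)\geq N^{-1}$. We take $\Q=\PP(\,\cdot\,|\mathcal B)$.

By \eqref{dynkin} and Lemma \ref{ibp}, the mean of $\pi_t(\varphi)-\pi_s(\varphi)$ under any admissible law has modulus at most $C_\varphi|t-s|^{1/2}+o(1)$. Conditioning $\Q$ on the sign of this increment gives an admissible law, unless that sign has $\Q$-probability less than $1/N$. Hence
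\[
\E_\Q|\pi_t(\varphi)-\pi_s(\varphi)|\leq C_\varphi|t-s|^{1/2}+o(1).
\]
A diagonal argument gives deterministic limits at rational times, and this bound extends the convergence to all times. If $t_*>-1$, then eventually $t_0$ is the initial time. In this case $\pi_{t_0}(\varphi)$ has $\PP$-variance $O(R^{-d})$ and its $\PP$-mean tends to $\int\rho_*\cdot\varphi$. As $\Q$ is admissible, the last claim follows.
\end{proof}

We keep these laws $\Q$. A function $f$ on $\{0,1\}^2$ is extended to $[0,1]^2$ so as to be affine in each variable.

\begin{lma}\label{lln}
For every such $f$ put $Y_z=f(\eta_t(\lfloor Ru\rfloor+z))-f(\rho_t(u))$. Then
\[
\int_{t_0}^0\int_{B_1}\ell^{-2d}\sum_{z,z'\in\Lambda(\ell)}|\E_\Q[Y_zY_{z'}]|\,du\,dt\to0 .
\]
In particular $\ell^{-d}\sum_z\gamma_zY_z\to0$ in $L^2(\Q\otimes dt\otimes du)$, uniformly over deterministic weights $|\gamma_z(t,u)|\leq1$.
\end{lma}

\begin{proof}
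Let $x=\lfloor Ru\rfloor$. The terms with $z=z'$ are negligible because $\ell\to\infty$. For $z\neq z'$ consider a product $\prod_k\eta_t^{i_k}(x_k)$ of distinct variables among the four variables $\eta^i_t(x+z)$, $\eta^i_t(x+z')$. It suffices to show that
\begin{equation}\label{mono}
\Big|\E_\Q\prod_k\eta_t^{i_k}(x_k)-\prod_k\rho_t^{i_k}(u)\Big|
\end{equation}
tends to zero after integrating in $t,u$ and averaging in $z,z'$.

Fix $r\in(0,\frac14)$ and let the $v_k$ be independent and uniform in $\Lambda(rR)$. Outside a set of $(v_k)$ of vanishing probability, replacing each $x_k$ by $x_k+v_k$ amounts to applying disjoint transpositions. This changes the expectation by at most $2\sum_kh_t(x_k,x_k+v_k)$. By Lemma \ref{diss}, the integrated and averaged error is at most $Cr+o(1)$.

After averaging over the $v_k$, the product becomes a product of averages of $\eta_t$ over cubes of radius $rR$. By Lemma \ref{limit} these converge in probability to the averages of $\rho_t$ over $u+[-r,r]^d$, provided this cube lies in $B_1$. We let $r\to0$ and conclude by Lebesgue's differentiation theorem and dominated convergence.
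\end{proof}

In particular $\bar\eta_t(\lfloor Ru\rfloor)\to\rho_t(u)$ in $L^2$. Since $\rho_*$ is homogeneous of degree zero, $\mathsf E_N\to\mathcal E(1)$ and $\mathsf E_{N/2}\to\mathcal E(\frac12)$ in $\Q$-probability. As $\Q(\mathcal A)=1$, the excess of $\rho$ satisfies
\begin{equation}\label{contra}
\mathcal E(1)\leq\delta\leq\mathcal E(\tfrac12).
\end{equation}

\subsection{Identification of the limit}

Let $G(t,u,z)$ be smooth and compactly supported in $(t_*,0)\times B_1\times Z$, and write $G_z(x)=G(t,x/R,z/\ell)$. Summation by parts in $x$ and Lemma \ref{lln} give
\begin{equation}\label{grad}
\ell^{-d}\sum_{z\in Z_\ell}N\big\langle G_z(x)\big(f(\eta(x+z))-f(\eta(x))\big)\big\rangle\to-\iiint f(\rho)\,z\cdot\nabla_uG .
\end{equation}
By Lemma \ref{ibp} the limit is bounded by $C\|G\|_{L^2}$. Take $f(s)=s^i$ and $G=z\cdot\chi(t,u)$ with a vector field $\chi$. This shows that $\nabla\rho\in L^2((t_*,0)\times B_1)$. Since $\rho_*\in H^1(B_1)$, we have $\nabla\rho\in L^2(\Cyl_1)$.

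\begin{lma}\label{current}
If $G$ is odd in $z$, then for any two functions $f,\tilde f$ on $\{0,1\}^2$,
\[
\ell^{-d}\sum_{z\in Z_\ell}N\big\langle G_z(x)\,\tilde f(\eta(x))\,f(\eta(x+z))\big\rangle\to\iiint G\,\tilde f(\rho)\,z\cdot\nabla f(\rho).
\]
\end{lma}

\begin{proof}
Let $\vartheta(t,u)$ be smooth, and suppose first that $\tilde f(\eta(x))$ is replaced by $\vartheta(t,x/R)$. Since $\sum_zG_z=0$, we may subtract $f(\eta(x))$ from $f(\eta(x+z))$. By \eqref{grad} the limit is then $\iiint G\vartheta\,z\cdot\nabla f(\rho)$.

To estimate the error of the replacement, we subtract instead $f(\eta(x+z'))$ and average over $z'\in Z_\ell$. Put $v=z'-z$ and rename $x+z$ as $x$. The error becomes
\[
\frac1{|Z_\ell|}\sum_{v\in\Lambda(2\ell)}N\big\langle g_v\,\big(f(\eta(x))-f(\eta(x+v))\big)\big\rangle,
\]
where
\[
g_v=\ell^{-d}\sum_{z:\ z,\,z+v\in Z_\ell}G_z(x-z)\Big(\tilde f(\eta(x-z))-\vartheta\Big(t,\frac{x-z}R\Big)\Big).
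\]
Because $0\notin Z_\ell$, the function $g_v$ involves neither $\eta(x)$ nor $\eta(x+v)$. So Lemma \ref{ibp} applies with $I=\{1,2\}$. By Lemma \ref{lln},
\[
\langle g_v^2\rangle^{1/2}\leq C_G\|\tilde f(\rho)-\vartheta\|_{L^2}+o(1),
\]
uniformly in $v$. We conclude by letting $\vartheta\to\tilde f(\rho)$ in $L^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $t_*\leq s<t\leq0$. We pass to the limit in \eqref{dynkin}. By Lemma \ref{lln}, $\mathsf W_N\to0$ and the continuity of $\kappa_I$, the coefficients $g^I_z$, viewed as step functions of $(x/R,z/\ell)$, converge in $L^2$ to
\[
G^I=1_{[s,t]}\,\kappa_I(z,\hat u,\rho)\,z\cdot\nabla(\xi_I\cdot\varphi).
\]
This function is deterministic and odd in $z$. By Lemma \ref{ibp}, replacing $g^I_z$ by a smooth odd $G$ as above costs at most $C\|G-G^I\|_{L^2}+o(1)$. We apply Lemma \ref{current} to both terms of $j^I_{x,x+z}$ and let $G\to G^I$. This yields
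\[
\int(\rho_t-\rho_s)\cdot\varphi\,du=\sum_I\iiint G^I\,z\cdot\big(o_I(\rho)\nabla e_I(\rho)-e_I(\rho)\nabla o_I(\rho)\big).
\]
We have $\int_Z\kappa_I\,z\otimes z\,dz=m_IA_I$. By \eqref{mob}, the last identity is \eqref{weak}. For $s<t\leq t_*$, \eqref{weak} holds because $\rho=\rho_*$ there. So $\rho$ is a weak solution on $\Cyl_1$, and \eqref{contra} contradicts Proposition \ref{decay}.
\end{proof}

\section{The translation invariant lattice gas}\label{sechost}

We now add $d$ species, written as spins $\sigma^i=2\eta^{i+2}-1$ for $1\leq i\leq d$. The letter $\eta$ continues to denote the first two species.

\subsection{Storing directions in a Gibbs state}

Since $d-1\geq2$, we can fix $\beta$ such that the nearest neighbour Ising model on $\Z^{d-1}$ has positive spontaneous magnetization. Its plus and minus states $\mu^\pm$ are ergodic under translations \cite{fv}. Let
\[
H=-\beta\sum_{i=1}^d\ \sum_{\{x,y\}:\ |x-y|=1,\ x_i=y_i}\sigma^i(x)\sigma^i(y).
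\]
The restrictions of the $\sigma^i$ to the hyperplanes $\{x_i=n\}$ do not interact. Given any sequence $\varsigma\colon\Z\to\{\pm\}$, we therefore get a Gibbs measure by making these restrictions independent, with laws $\mu^{\varsigma(n)}$. Let $\theta_x\sigma=\sigma(x+\cdot)$.

\begin{lma}\label{code}
For every $\varepsilon>0$ there are a Gibbs measure $\mu$ of this form and a function $\Omega(\sigma)\in S^{d-1}$ of finitely many spins such that
\[
Y_R=R^{-d}\int_{B_R}|\Omega(\theta_{\lfloor y\rfloor}\sigma)-\hat y|\,dy
\]
satisfies $\mu(Y_R)\leq\varepsilon/2$ and $\operatorname{Var}_\mu Y_R\leq C_\varepsilon/R$ for all large $R$.
\end{lma}

\begin{proof}
Let $P$ be a large integer and $m=2P^2$. We give each integer $n\neq0$ the label
\[
l(n)=\big(\operatorname{sign}n,\ \lfloor P\log|n|\rfloor\bmod P^2\big),
\]
identify the labels with $1,\dots,m$, and put $l(0)=1$. Let $\varsigma(n)=+$ if and only if $(n\bmod m)<l(n)$, with residues taken in $\{0,\dots,m-1\}$. If $l$ is constant on $\{n,\dots,n+m-1\}$, then $\varsigma$ has exactly $l(n)$ plus signs on this interval.

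Call $x\in\Z^d$ regular if its coordinates are nonzero and $|x_i|/|x_k|\leq e^{P/3}$ for all $i,k$. For regular $x$ the integers $\lfloor P\log|x_i|\rfloor-\lfloor P\log|x_1|\rfloor$ have modulus less than $P^2/2$. So they are determined by $l(x_1),\dots,l(x_d)$. Hence two regular points with the same labels have directions within $C/P$ of each other.

We define $\Omega$ as follows. For $1\leq i\leq d$ and $0\leq n<m$, take the majority sign of $\sigma^i$ on $\{x_i=n\}\cap\Lambda(r)$, where $r\geq m$. For each $i$, count the plus signs. Let $\Omega$ be the direction of a fixed regular point which has these counts as its labels. If there is no such point, let $\Omega$ be a fixed unit vector.

Let $x$ be regular, and suppose that $l$ is constant on each $\{x_i,\dots,x_i+m-1\}$. If the $dm$ majority signs of $\theta_x\sigma$ agree with $\varsigma$, then $|\Omega(\theta_x\sigma)-\hat x|\leq C/P$. By ergodicity, the probability of agreement tends to $1$ as $r\to\infty$, uniformly in $x$. The labels change $O(P\log R)$ times in $[-2R,2R]$. So the remaining sites form a fraction at most $Ce^{-P/3}+o(1)$ of $B_R$ as $R\to\infty$. Choosing first $P$ and then $r$ large gives the bound on the mean.

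Finally, $\Omega(\theta_x\sigma)$ and $\Omega(\theta_y\sigma)$ are independent if $|x_i-y_i|\geq m$ for all $i$. The other pairs form a fraction $O(m/R)$. This gives the bound on the variance.
\end{proof}

\subsection{The stationary measure}

Since $\rho_*^1$ is a strictly increasing function of $\hat u_1$,
\[
z_*:=\int_{B_1}\hat u_1\,\rho_*^1(u)\,du>0 .
\]
Choose $\delta\in(0,\delta_0]$ with $(2\delta|B_1|)^{1/2}\leq z_*/2$. Take $\ell,N_0,\varepsilon$ from Proposition \ref{step}, and then $\mu,\Omega$ from Lemma \ref{code}. The lattice gas has two kinds of moves:
\begin{itemize}
\item each $\sigma^i$ is exchanged between any two nearest neighbours at rate $e^{-(H\circ T-H)/2}$;
\item $\eta$ moves with the rates \eqref{rates}, where $\omega(x)=\Omega(\theta_x\sigma)$.
\end{itemize}
Assumptions \textbf{A1} and \textbf{A3} hold by construction. So does \textbf{A2}, since moves of the second kind change neither $H$ nor their own rate.

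We start with $\sigma$ distributed according to $\mu$ and, independently, with $\eta$ distributed according to the product measure with means $\rho_*$. Let $\nu_s$ be the law at time $s$. The process is Feller on a compact space. So the averages $s^{-1}\int_0^s\nu_r\,dr$ have weak limit points as $s\to\infty$, and each of them is stationary \cite[Chapter I]{liggett}.

\begin{thm}\label{main}
Let $\nu$ be such a limit point. For all large $N$ and $R=N\ell$,
\begin{equation}\label{dipole}
R^{-d}\int_{B_R}\hat y_1\,\nu\big(\bar\eta^1(\lfloor y\rfloor)\big)\,dy\geq\frac{z_*}2 .
\end{equation}
In particular $\nu$ is neither canonical Gibbs nor reversible.
\end{thm}

\begin{proof}
Fix $s_1>0$. At first we keep only those moves of $\eta$ which are based in a large finite set $\Gamma$. The process $\sigma$ evolves autonomously and is stationary with law $\mu$. Conditionally on its trajectory, $\eta$ is the chain of Section \ref{secenv} in the environment $\omega_s(x)=\Omega(\theta_x\sigma_s)$.

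The variable $\mathsf W_N$ is bounded by a time average of $Y_{N\ell}(\sigma_s)$. Lemma \ref{code} and the inequalities of Jensen and Chebyshev show that $\mathsf W_N>\varepsilon$ has probability at most $C/N$ for large $N$. By Proposition \ref{step}, the event $\{\mathsf E_N\leq\delta,\ \mathsf E_{N/2}>\delta\}$ thus has probability at most $CN^{-1/2}$, whenever $N$ is large and even and $\Gamma\supset\Lambda(5N\ell)$. Neither the constants nor the threshold for $N$ depend on $s_1$ or $\Gamma$.

We always have $\mathsf E_N\leq2|B_1|\min\{1,s_1/N^2\}$. So for a given $N$ there is an $n$ such that $\mathsf E_{2^nN}\leq\delta$ surely. Let $\Gamma\supset\Lambda(5\cdot2^nN\ell)$. A union bound over the scales $2N,4N,\dots,2^nN$ gives
\begin{equation}\label{uniform}
\E\,\mathsf E_N\leq\delta+C\sum_{k\geq1}(2^kN)^{-1/2}\leq2\delta
\end{equation}
for all $N\geq N_1$, where $N_1$ is independent of $s_1$. As $\Gamma\uparrow\Z^d$, expectations of local functions at fixed times converge to those of the full process \cite[Chapter I]{liggett}. So \eqref{uniform} holds for the full process and every $s_1$.

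For $s_1\geq N^2$, the Cauchy--Schwarz inequality and \eqref{uniform} yield
\[
\frac1{N^2}\int_{s_1-N^2}^{s_1}R^{-d}\int_{B_R}\hat y_1\,\nu_s\big(\bar\eta^1(\lfloor y\rfloor)\big)\,dy\,ds\geq z_*-(2\delta|B_1|)^{1/2}\geq\frac{z_*}2 .
\]
Averaging over $s_1=N^2,2N^2,\dots$ proves \eqref{dipole}.

Since $H$ does not depend on $\eta^1$, a canonical Gibbs measure is invariant under every $T^{\{1\}}_{xy}$. Its density of the first species is then constant, and the left-hand side of \eqref{dipole} vanishes. So $\nu$ is not canonical Gibbs. By Section \ref{seclow} it is not reversible either. This also proves Theorem A.
\end{proof}

\begin{remark}
The proof uses only that $\sigma$ is autonomous and leaves $\mu$ invariant. We may therefore update $\sigma$ by heat bath spin flips instead. This gives a translation invariant, finite range, reversible dynamics in which only two particle numbers are conserved, and which has a non-reversible stationary measure.
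\end{remark}

\begin{thebibliography}{99}

\bibitem{al}
Marco Avellaneda and Fang-Hua Lin.
\newblock Compactness methods in the theory of homogenization.
\newblock {\em Comm. Pure Appl. Math.}, 40:803--847, 1987.

\bibitem{brw}
Vladimir~I. Bogachev, Michael R\"ockner, and Feng-Yu Wang.
\newblock Invariance implies Gibbsian: some new results.
\newblock {\em Comm. Math. Phys.}, 248:335--355, 2004.

\bibitem{degiorgi}
Ennio De~Giorgi.
\newblock Un esempio di estremali discontinue per un problema variazionale di tipo ellittico.
\newblock {\em Boll. Un. Mat. Ital. (4)}, 1:135--137, 1968.

\bibitem{frehse}
Jens Frehse.
\newblock An irregular complex valued solution to a scalar uniformly elliptic equation.
\newblock {\em Calc. Var.}, 33:263--266, 2008.

\bibitem{fv}
Sacha Friedli and Yvan Velenik.
\newblock {\em Statistical Mechanics of Lattice Systems}.
\newblock Cambridge University Press, 2017.

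\bibitem{fritz}
J\'ozsef Fritz.
\newblock Stationary measures of stochastic gradient systems, infinite lattice models.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 59:479--490, 1982.

\bibitem{georgii}
Hans-Otto Georgii.
\newblock {\em Canonical Gibbs Measures}.
\newblock Lecture Notes in Mathematics 760. Springer, Berlin, 1979.

\bibitem{gm}
Enrico Giusti and Mario Miranda.
\newblock Un esempio di soluzioni discontinue per un problema di minimo relativo ad un integrale regolare del calcolo delle variazioni.
\newblock {\em Boll. Un. Mat. Ital. (4)}, 1:219--226, 1968.

\bibitem{gpv}
M.~Z. Guo, G.~C. Papanicolaou, and S.~R.~S. Varadhan.
\newblock Nonlinear diffusion limit for a system with nearest neighbor interactions.
\newblock {\em Comm. Math. Phys.}, 118:31--59, 1988.

\bibitem{holley}
Richard Holley.
\newblock Free energy in a Markovian model of a lattice spin system.
\newblock {\em Comm. Math. Phys.}, 23:87--99, 1971.

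\bibitem{hs}
Richard Holley and Daniel~W. Stroock.
\newblock In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state.
\newblock {\em Comm. Math. Phys.}, 55:37--45, 1977.

\bibitem{jacod}
Jean Jacod.
\newblock Multivariate point processes: predictable projection, Radon--Nikodym derivatives, representation of martingales.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 31:235--253, 1975.

\bibitem{jk}
Benedikt Jahnel and Jonas K\"oppl.
\newblock On the long-time behaviour of reversible interacting particle systems in one and two dimensions.
\newblock {\em arXiv:2303.10640}, 2023.

\bibitem{kov}
Claude Kipnis, Stefano Olla, and S.~R.~S. Varadhan.
\newblock Hydrodynamics and large deviation for simple exclusion processes.
\newblock {\em Comm. Pure Appl. Math.}, 42:115--137, 1989.

\bibitem{leonard}
Christian L\'eonard.
\newblock Girsanov theory under a finite entropy condition.
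\newblock In {\em S\'eminaire de Probabilit\'es XLIV}, pages 429--465. Springer, Heidelberg, 2012.

\bibitem{liggett}
Thomas~M. Liggett.
\newblock {\em Interacting Particle Systems}.
\newblock Springer, New York, 1985.

\bibitem{quastel}
Jeremy Quastel.
\newblock Diffusion of color in the simple exclusion process.
\newblock {\em Comm. Pure Appl. Math.}, 45:623--679, 1992.

\end{thebibliography}

\end{document}
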